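\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Global Well-Posedness of Chemotaxis Systems with\\ Nonlinear Conservative Noise: the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Keller--Segel system on $\R^d$ and $\T^d$, $d\ge2$, driven by Stratonovich noise of the type $\nabla\cdot(u^\gamma\circ dW)$. This noise is local, and it conserves the mass and every $L^p$ norm. We prove that for $\gamma>\frac32-\frac1d$, noise of any positive intensity prevents blow-up with probability one. This holds for all bounded integrable densities, in both the parabolic--elliptic and the fully parabolic system, and all moments of the supremum norm stay bounded in time. In the plane every superlinear power is covered. The exponent is optimal: for each $1\le\gamma\le\frac32-\frac1d$ there is a noise coefficient of order $\gamma$ for which concentrated data blow up. The main tool is an It\^o formula for the interaction of two entropies.
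\end{abstract}

\section{Introduction}

This paper concerns the global solvability of the following stochastic partial differential equation on $\cO\times(0,\infty)$, where $\cO$ is $\R^d$ or the torus $\T^d$ and $d\ge2$:
\begin{equation}\label{main}
\left\{
\begin{array}{l}
du=\Delta u\,dt-\nabla\cdot(\chi u\nabla v)\,dt-\sum_{k=1}^\infty\nabla\cdot\big(\sigma(u)e_k\big)\circ dW^k_t,\\[2pt]
\kappa\,\partial_tv=\Delta v+u-v,
\end{array}
\right.
\end{equation}
with the initial condition $u(0)=u_0$ and, when $\kappa>0$, $v(0)=v_0$. Here $\chi>0$, $\kappa\ge0$, the $W^k$ are independent Brownian motions, the $e_k$ are divergence-free vector fields, and $\circ$ denotes Stratonovich integration. The example to keep in mind is $\sigma(u)=u^\gamma$ with constant fields. The noise is then $\sqrt{2\nu}\,\nabla\cdot(u^\gamma\circ dW_t)$, where $W$ is a Brownian motion in $\R^d$ and $\nu>0$ is the intensity.

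Without noise, (\ref{main}) is the model of Keller and Segel \cite{KS} for cells of density $u$ that climb the gradient of a signal $v$ which they secrete. Its solutions can blow up in finite time, for large mass when $d=2$ and for arbitrarily small mass when $d\ge3$; see for instance \cite{BDP,W}. The noise in (\ref{main}) describes a random incompressible flow to which the cells respond in a density-dependent way. It neither creates nor removes cells, and it drops out of the balance law of $\int\eta(u)\,dx$ for every function $\eta$.

Whether noise can prevent chemotactic blow-up has been studied along two lines. The first uses superlinear multiplicative It\^o noise. Chen, Zhai and Zhang \cite{CZZ} obtained global solutions on planar domains for noise of the form $\|u\|_q^ru\,dW$, and the fully parabolic system was treated in \cite{WLH}. Chen and Zhang \cite{CZ} then proved global existence in every dimension for the local noise $u^r\,dW$ with $r>3/2$, with further results at $r=3/2$. These theorems hold with probability one, but the noise acts as a damping. Indeed, it is shown in \cite{CZ} that the population becomes extinct almost surely.

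The second line uses noise that conserves mass. Flandoli, Galeati and Luo \cite{FGL} showed that linear transport noise, $\sigma(u)=u$, delays blow-up with high probability, provided that it is chosen according to the size of the data. High probability results are also known for stochastic Couette flows \cite{KT} and for random diffusion \cite{RS}; see \cite{KX} for deterministic mixing. A fixed linear transport noise does not work for all data: on $\R^2$, solutions of large mass blow up almost surely \cite{MT,MST}. The Dean--Kawasaki coefficient $\sqrt u$ is studied in \cite{JSW}. To our knowledge, no fixed, local, mass-conserving noise was known to prevent blow-up for all data.

We show that such a noise exists, that it may be arbitrarily weak, and we find the order of growth that is needed. Put
\[
\gamma_c=\frac32-\frac1d .
\]
If $\sigma$ is of order $\gamma>\gamma_c$, for example $\sigma(u)=u^\gamma$, then (\ref{main}) is globally well posed for all data, and all moments of $\|u(t)\|_\infty$ are bounded uniformly in time (Theorem \ref{thm1}). This statement is false for every $\gamma\in[1,\gamma_c]$ (Theorem \ref{thm2}). For $d=2$ the dichotomy holds within the pure powers. For $d\ge3$ and $1<\gamma\le\gamma_c$ our counterexample is an oscillating coefficient, and we do not decide the case of the pure power. We do not treat domains with boundary.

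Estimates of $L^p$ norms cannot detect the noise. Its effect is that the level set $\{u=\xi\}$ is moved at a speed proportional to $\sigma'(\xi)$, so that different levels are pulled apart. We measure this by the functional $\int u^p(1-\Delta)^{-1}u\,dx$. Its It\^o differential contains the local term
\[
-\nu\int_\cO\int_0^u\!\!\int_0^u p\,\xi^{p-1}\big(\sigma'(\xi)-\sigma'(\xi')\big)^2\,d\xi\,d\xi'\,dx ,
\]
which has the size of $\int u^{p+2\gamma-1}$. The aggregation terms have essentially the size of $\int u^{p+2-2/d}$, and comparing the two gives $\gamma_c$.

Several ingredients have earlier sources. Stochastic fluxes were introduced by Lions, Perthame and Souganidis \cite{LPS}, and their smoothing effect on conservation laws was studied by Gess and Souganidis \cite{GS}. Pairing two entropies is a stochastic counterpart of the interaction identities for one-dimensional conservation laws; see Golse and Perthame \cite{GP}. The $L^1$ computation in our uniqueness proof is of the kind used in \cite{DG,FG}. The number $2\gamma_c-1=2-2/d$ is the critical exponent for Keller--Segel systems with porous medium diffusion \cite{S,BCL}, and our blow-up proof adapts the free energy and second moment argument of those papers.

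Section 2 contains the assumptions and the main results. Section 3 constructs the unique maximal local solution. Global existence is proved in Section 4, and blow-up for $\gamma\le\gamma_c$ in Section 5.

\section{Statement of the Main Results}

The Brownian motions are defined on a filtered probability space $(\Omega,\mathcal F,\{\mathcal F_t\},\Pb)$ satisfying the usual conditions. We write $\|\cdot\|_p$ for the norm of $L^p(\cO)$ and $\la\cdot,\cdot\ra$ for the $L^2$ pairing. Let $P_t=e^{t\Delta}$ and $G=(1-\Delta)^{-1}$. Convolution operators are identified with their kernels, and $\|f\|_{H^{-1}}^2=\la f,Gf\ra$. On the torus, $|x|$ is the distance to the origin. The constants $c,C>0$ may change from line to line.

The initial data are deterministic and always satisfy
\[
0\le u_0\in L^1\cap L^\infty,\qquad m_0:=\|u_0\|_1,\qquad 0\le v_0\in W^{2,2}\cap W^{2,\infty}.
\]
Terms containing $v_0$ are omitted when $\kappa=0$. We put
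\[
b=\chi\nabla v,\qquad \omega=\frac1{2+2\kappa}.
\]
The following linear estimates are classical.

\begin{lem}\label{lin}
Let $d<\ell\le\infty$.
\begin{itemize}
\item[(i)] Let $0<\alpha<1$, $\cK(x)=|x|^{\alpha-d}e^{-|x|/2}$ and $G_\varepsilon=\int_\varepsilon^\infty e^{-t}P_t\,dt$. Then $0\le G\le C\cK$ and $|x|^\alpha|\nabla^2G_\varepsilon(x)|\le C\cK(x)$, uniformly in $\varepsilon>0$. Moreover $\nabla G\in L^1$, the operator $G$ maps $L^s$ into $W^{2,s}$ for $1<s<\infty$, and
\begin{equation}\label{green}
\|Gf\|_\infty\le C\|f\|_{\ell/2},\qquad \big\||\nabla G|*f\big\|_\infty\le C\|f\|_\ell .
\end{equation}
\item[(ii)] Let $v$ solve the second equation of (\ref{main}) and let $s,\rho\in[2,\infty)$. With constants independent of $T$,
\begin{align}
\int_0^Te^{\omega t}\|v\|_{W^{2,s}}^s\,dt&\le C\|v_0\|_{W^{2,s}}^s+C\int_0^Te^{\omega t}\|u\|_s^s\,dt,\label{v1}\\
\int_0^Te^{\omega t}\|\nabla v\|_\infty^\rho\,dt&\le C\|\nabla v_0\|_\infty^\rho+C\int_0^Te^{\omega t}\|u\|_\ell^\rho\,dt,\label{v2}\\
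\sup_{t\le T}\|\nabla v\|_\infty&\le\|\nabla v_0\|_\infty+C\sup_{t\le T}\|u\|_\infty.\label{v3}
\end{align}
\end{itemize}
\end{lem}

Part (i) follows from the Gaussian bounds for $P_t$ and the Calder\'on--Zygmund inequality, and it contains (ii) for $\kappa=0$. For $\kappa>0$, multiply $u$ and $v$ by $e^{\omega t/s}$ or $e^{\omega t/\rho}$. This replaces $-v$ in the equation by $-av$ with $a\ge1/2$. Then (\ref{v1}) is maximal $L^s$ regularity \cite{HP}. The other two bounds follow from Duhamel's formula, the estimate $\|\nabla P_tf\|_\infty\le C(1+t^{-\frac12-\frac d{2\ell}})\|f\|_\ell$, and Young's inequality in time.

\medskip
We impose the following conditions on the noise.
\begin{itemize}
\item[{\bf (H-1)}] The fields $e_k:\cO\to\R^d$ are divergence free, and for some $\nu,K>0$ and $\alpha\in(0,1)$,
\[
\sum_ke_k(x)\otimes e_k(x)=2\nu I,\qquad \sum_k|e_k(x)-e_k(y)|^2\le K|x-y|^\alpha,\qquad x,y\in\cO.
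\]
\item[{\bf (H-2)}] $\sigma\in C^1([0,\infty))\cap C^2((0,\infty))$, $\sigma(0)=0$, and $|\sigma''(z)|\le Kz^{\beta-1}$ on $(0,1]$ for some $\beta\in(0,\frac12]$.
\item[{\bf (H-3)}] $\sigma$ is \emph{of order} $\gamma\ge1$, meaning that $|\sigma'(z)|\le K(1+z)^{\gamma-1}$ and
\[
\liminf_{z\to\infty}\ z^{-2\gamma}\int_0^z\!\!\int_0^z\big(\sigma'(\xi)-\sigma'(\xi')\big)^2\,d\xi\,d\xi'>0 .
\]
\end{itemize}
Condition (H-1) allows $d$ constant fields, as well as smooth or rough incompressible isotropic Kraichnan fields. The double integral in (H-3) equals $2z\int_0^z\sigma'^2-2\sigma(z)^2$. For $\sigma(z)=z^\gamma$ this is $\frac{2(\gamma-1)^2}{2\gamma-1}z^{2\gamma}$. Hence $z^\gamma$ satisfies (H-2) and is of order $\gamma$ whenever $\gamma>1$. The function $\sin z$ is of order $1$.

By (H-1), the It\^o form of the first equation in (\ref{main}) is
\begin{equation}\label{itoform}
du=\big[\Delta\Phi(u)-\nabla\cdot(ub)\big]dt-\sum_ke_k\cdot\nabla\sigma(u)\,dW^k,\qquad \Phi(z)=z+\nu\int_0^z\sigma'(\xi)^2\,d\xi .
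\end{equation}

\begin{defn}
A triple $(u,v,\tau)$ is a \emph{local solution} of (\ref{main}) if there are bounded stopping times $\zeta_l\uparrow\tau$ such that, for each $l$:
\begin{enumerate}
\item $u(\cdot\wedge\zeta_l)$ is a continuous adapted $L^2$-valued process, and almost surely $0\le u\in L^\infty((0,\zeta_l)\times\cO)\cap L^2(0,\zeta_l;H^1)$;
\item on $[0,\zeta_l]$, $v$ is the $L^2$-valued solution of the second equation of (\ref{main}), and (\ref{itoform}) holds in $H^{-1}$.
\end{enumerate}
It is \emph{maximal} if $\sup_{t<\tau}\|u(t)\|_\infty=\infty$ a.s.\ on $\{\tau<\infty\}$, and \emph{global} if $\tau=\infty$ a.s.
\end{defn}

Our first result is proved in Section 4.

\begin{thm}\label{thm1}
Let $\cO=\R^d$ or $\T^d$ with $d\ge2$, and let $\chi>0$, $\nu>0$ and $\kappa\ge0$ be arbitrary. Assume {\bf (H-1)}, {\bf (H-2)} and {\bf (H-3)} with $\gamma>\frac32-\frac1d$. Then for all initial data the system (\ref{main}) has a unique global solution. Almost surely $\|u(t)\|_1=m_0$ for all $t$, and for every $n\ge1$,
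\begin{equation}\label{moments}
\E\sup_{t\le t'\le t+1}\|u(t')\|_\infty^n\le C+C_0e^{-\omega t},\qquad t\ge0 .
\end{equation}
The constants do not depend on $t$, and $C$ depends on the initial data only through $m_0$.
\end{thm}

Our second result, proved in Section 5, shows that the condition on $\gamma$ cannot be weakened.

\begin{thm}\label{thm2}
Let $\cO=\R^d$ and $\kappa=0$, and assume {\bf (H-1)}. Let $\phi\ge0$ be bounded and compactly supported, with mass $m_0>0$. Let $\tau^r$ be the lifetime of the maximal solution with $u_0=r^{-d}\phi(\cdot/r)$. Then
\[
\lim_{r\to0}\Pb(\tau^r\le T)=1\qquad\text{for every }T>0
\]
in each of the following cases.
\begin{itemize}
\item[(i)] $\sigma$ satisfies {\bf (H-2)} and $\|\sigma'\|_\infty<\infty$. If $d=2$, we also require $\chi m_0>8\pi(1+\nu\|\sigma'\|_\infty^2)$.
\item[(ii)] $d\ge3$, $1<\gamma\le\frac32-\frac1d$, and $\sigma$ is the smooth coefficient of order $\gamma$ given by Lemma \ref{sigma}, which depends only on $\gamma$ and $\nu$. If $\gamma=\frac32-\frac1d$, we also require $\phi$ to be a sufficiently large multiple of an arbitrary fixed profile.
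\end{itemize}
\end{thm}

Part (i) is the second moment argument, used in \cite{MT,MST} for linear $\sigma$. Part (ii) is new. The two theorems together give the following.

\begin{cor}
Let $\cO=\R^d$, $\kappa=0$ and $\gamma\ge1$, and assume {\bf (H-1)}. Solutions are global for all data and all coefficients satisfying {\bf (H-2)} and {\bf (H-3)} if and only if $\gamma>\frac32-\frac1d$. For $d=2$ and $\sigma(u)=u^\gamma$, solutions are global for all data if and only if $\gamma>1$.
\end{cor}

\section{Existence and Uniqueness of Local Solutions}

In this section we assume only (H-1) and (H-2). Stochastic integrals will be estimated by the following consequence of Minkowski's inequality:
\begin{equation}\label{mink}
\Big(\sum_k\la f,e_k\cdot F\ra^2\Big)^{1/2}\le\sqrt{2\nu}\int_\cO|f||F|\,dx .
\end{equation}
For $f,h\in L^2$ and a bounded operator $J:H^{-1}\to H^1$, put
\[
\cQ_J(f,h)=\sum_k\big\la\nabla\cdot(fe_k),J\,\nabla\cdot(he_k)\big\ra .
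\]
The series converges because $\sum_k\|fe_k\|_2^2=2\nu d\|f\|_2^2$. We begin by showing that $\cQ_G$ is local up to an integrable kernel. From now on $\cK$ is formed with the exponent $\alpha$ of (H-1).

\begin{lem}\label{Q}
For $f,h\in L^2$ we have $|\cQ_G(f,h)-2\nu\la f,h\ra|\le C\la|f|,\cK*|h|\ra$.
\end{lem}

\begin{proof}
Integration by parts gives
\[
\cQ_{G_\varepsilon}(f,h)=-\iint f(x)h(y)\sum_ke_k(x)\cdot\nabla^2G_\varepsilon(x-y)e_k(y)\,dx\,dy .
\]
For a symmetric matrix $A$, (H-1) implies
\[
\sum_ke_k(x)\cdot Ae_k(y)=2\nu\operatorname{tr}A-\frac12\sum_k\big(e_k(x)-e_k(y)\big)\cdot A\big(e_k(x)-e_k(y)\big).
\]
By Lemma \ref{lin}(i), it follows that $|\cQ_{G_\varepsilon}(f,h)+2\nu\la f,\Delta G_\varepsilon h\ra|\le C\la|f|,\cK*|h|\ra$. Let $\varepsilon\to0$ and use $\Delta G=G-I$ and $G\le C\cK$.
\end{proof}

\subsection{Existence for a Cut-off Equation}

Fix an integer $N>\|u_0\|_\infty$. Define functions on $\R$ by
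\[
\theta_N(z)=\big(z\wedge(2N-z)\big)_+,\qquad\sigma_N(z)=\int_0^z\sigma'(\xi_+\wedge N)\,d\xi,\qquad\Phi_N(z)=z+\nu\int_0^z\sigma_N'(\xi)^2\,d\xi .
\]
They are Lipschitz, and on $[0,N]$ they agree with $z$, $\sigma(z)$ and $\Phi(z)$. Consider
\begin{equation}\label{cut}
du=\big[\Delta\Phi_N(u)-\nabla\cdot(\theta_N(u)b)\big]dt-\sum_ke_k\cdot\nabla\sigma_N(u)\,dW^k,\qquad u(0)=u_0,
\end{equation}
coupled with the unchanged equation for $v$. A solution on $[0,\zeta]$, where $\zeta$ is a stopping time bounded by a constant $T$, is an adapted process with paths in $C([0,\zeta];L^2)\cap L^2(0,\zeta;H^1)$ that satisfies (\ref{cut}) in $H^{-1}$. We drop the index $N$ from the three functions in the rest of this section.

We use the standard It\^o formula for integral functionals, obtained by mollification in space; see \cite{Kr} and \cite[Appendix A]{DHV}. Suppose that $U$ has the path regularity above and $dU=\nabla\cdot F\,dt+\sum_kg_k\,dW^k$, where $|F|$ and $\|g\|_{\ell^2}$ are square integrable in space and time. If $\eta\in C^2(\R)$, $\eta(0)=0$, $\eta''$ is bounded and $\varphi\in C_c^\infty(\cO)$, then
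\begin{equation}\label{gito}
d\la\eta(U),\varphi\ra=\Big[-\la F,\nabla(\eta'(U)\varphi)\ra+\frac12\sum_k\la\eta''(U)g_k^2,\varphi\ra\Big]dt+\sum_k\la\eta'(U)g_k,\varphi\ra\,dW^k .
\end{equation}
If also $\eta'(0)=0$, one may take $\varphi=1$.

Put $\Phi_\eta(z)=\int_0^z\eta'\Phi'$ and $q_\eta(z)=\int_0^z\eta'\sigma'$. For a solution of (\ref{cut}), the two terms containing $\nu\eta''\sigma'^2|\nabla u|^2$ cancel, and (\ref{gito}) becomes
\begin{align}
d\la\eta(u),\varphi\ra&=\cD_\eta(\varphi)\,dt+\sum_k\la q_\eta(u),e_k\cdot\nabla\varphi\ra\,dW^k,\label{ent}\\
\cD_\eta(\varphi)&:=\la\Phi_\eta(u),\Delta\varphi\ra-\la\eta''(u)|\nabla u|^2,\varphi\ra+\la\theta(u)b,\nabla(\eta'(u)\varphi)\ra.\nonumber
\end{align}
When $\eta'(0)=0$ we have $q_\eta(u)\in W^{1,1}$, so $\int e_k\cdot\nabla q_\eta(u)=0$. The choice $\varphi=1$ then gives the pathwise identity
\begin{equation}\label{ent1}
\frac d{dt}\int_\cO\eta(u)+\int_\cO\eta''(u)|\nabla u|^2=\int_\cO\eta''(u)\theta(u)\,b\cdot\nabla u .
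\end{equation}

\begin{lem}\label{basic}
Every solution of (\ref{cut}) on $[0,\zeta]$ satisfies $0\le u\le2N$, $\|u(t)\|_1=m_0$ and $u\in C([0,\zeta];L^1)$ almost surely. For a deterministic constant $C_{N,T}$,
\begin{equation}\label{apr}
\sup_{t\le\zeta}\|b\|_\infty+\int_0^\zeta\|u\|_{H^1}^2\,dt+\int_0^\zeta\!\!\int_{\{u>0\}}u^{2\beta-1}|\nabla u|^2\,dx\,dt\le C_{N,T}.
\end{equation}
If $\cO=\R^d$ and $\int|x|^2u_0<\infty$, then $\E\sup_{t\le\zeta}(\int|x|^2u)^2<\infty$, and (\ref{cut}) may be tested with $|x|^2$.
\end{lem}

\begin{proof}
In (\ref{ent1}) take a convex $\eta\ge0$ whose zero set is $[0,2N]$. Then $\eta''\theta=0$, so $0\le u\le2N$. The bound on $b$ follows from (\ref{v3}). The $H^1$ bound follows from $\eta(z)=z^2$ and Gronwall's inequality.

Conservation of mass is clear on $\T^d$. On $\R^d$ let $\varphi_R(x)=\exp(1-\sqrt{1+|x/R|^2})$ for $R\ge1$. These functions increase to $1$, and $|\nabla\varphi_R|+|\Delta\varphi_R|\le C\varphi_R/R$. Since $\Phi(u)+\theta(u)+|\sigma(u)|\le C_Nu$, the drift and diffusion coefficients of the process $\la u,\varphi_R\ra$ are bounded by $C\la u,\varphi_R\ra/R$. By the inequalities of Doob and Gronwall,
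\[
\E\sup_{t\le\zeta}|\la u(t)-u_0,\varphi_R\ra|^2\le CR^{-2}.
\]
Hence the mass is conserved, and continuity in $L^1$ follows from Scheff\'e's lemma. The same argument with $(1+|x|^2)\varphi_R$ bounds the second moment uniformly in $R$. Dominated convergence then gives the last assertion.

Finally, take $\eta''(z)=(|z|+\varepsilon)^{2\beta-1}$ in (\ref{ent1}). The right side is at most $\frac12\int\eta''(u)|\nabla u|^2+C\int u^{1+2\beta}$, and $\eta(u_0)\le Cu_0^{1+2\beta}$. Letting $\varepsilon\to0$ completes the proof of (\ref{apr}).
\end{proof}

\begin{prop}\label{exist}
On some stochastic basis, (\ref{cut}) has a solution defined for all $t\ge0$.
\end{prop}

\begin{proof}
Let $\Pi_n$ be the Fourier projection onto frequencies of size at most $n$. Apply $\Pi_n$ to the data and to the right side of (\ref{cut}). Together with the signal equation, this gives a stochastic differential equation for $(u_n,v_n)$ with locally Lipschitz coefficients in the Hilbert space $(\Pi_nL^2)^2$.

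In the It\^o formula for $\|u_n\|_2^2$ the stochastic integral vanishes as in (\ref{ent1}), and the It\^o correction is at most $2\nu\|\nabla\sigma(u_n)\|_2^2$. Therefore
\[
\frac d{dt}\|u_n\|_2^2+\|\nabla u_n\|_2^2\le N^2\chi^2\|\nabla v_n\|_2^2 .
\]
By (\ref{v1}) and Gronwall's inequality, $u_n$ is global and bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ by a deterministic constant independent of $n$. The equation then gives $\E\|u_n(t)-u_n(t')\|_{H^{-1}}^4\le C|t-t'|^2$ on $[0,T]$. Thus the laws of $u_n$ are tight in $L^2_{\rm loc}([0,\infty)\times\cO)\cap C([0,\infty);H^{-2}_{\rm loc})$.

By Skorokhod's theorem we may assume that a subsequence converges almost surely, together with the driving Brownian motions. Then $\Phi(u_n)$, $\sigma(u_n)$ and $\theta(u_n)$ converge in $L^2_{\rm loc}$. Since the signal equation is linear, $\nabla v_n$ converges weakly in $L^2(0,T;L^2)$. Using (\ref{mink}) for the stochastic integral, we pass to the limit in the equation tested with $\varphi\in C_c^\infty$. The limit belongs to $L^2(0,T;H^1)$, its drift to $L^2(0,T;H^{-1})$, and its diffusion coefficient to $L^2(0,T;L^2(\cO;\ell^2))$. It therefore has continuous paths in $L^2$ \cite{Kr}.
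\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{unique}
Two solutions $u_1,u_2$ of (\ref{cut}) on $[0,\zeta]$, with the same data and the same Brownian motions, coincide almost surely.
\end{prop}

\begin{proof}
Constants may depend on $N$, $T$ and the data. Put $U=u_1-u_2$, $B=b_1-b_2$ and $S=\sigma(u_1)-\sigma(u_2)$. By (\ref{v1}),
\begin{equation}\label{B}
\int_0^t\|B\|_{H^1}^2\,dt'\le C\int_0^t\|U\|_2^2\,dt',\qquad t\le\zeta .
\end{equation}

\emph{Step 1: an $L^1$ estimate.} Choose even $C^2$ functions $\eta_\delta\to|\cdot|$ with $\eta_\delta(0)=0$, $|\eta_\delta'|\le1$ and $0\le\eta_\delta''\le\frac2\delta\one_{(-\delta,\delta)}$. Formula (\ref{gito}) gives
\begin{align}
d\int\eta_\delta(U)={}&\int\eta_\delta''(U)\Big[-|\nabla U|^2+\nu\big(\sigma'(u_1)-\sigma'(u_2)\big)^2\nabla u_1\cdot\nabla u_2+\big(\theta(u_1)-\theta(u_2)\big)b_1\cdot\nabla U\Big]dx\,dt\nonumber\\
&-\la\eta_\delta'(U),\nabla\cdot(\theta(u_2)B)\ra\,dt+dM^\delta,\label{L1}
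\end{align}
where $dM^\delta=\sum_k\la\eta_\delta''(U)S,e_k\cdot\nabla U\ra\,dW^k$. By (H-2),
\[
\big(\sigma'(u_1)-\sigma'(u_2)\big)^2\le C\big(u_1^\beta-u_2^\beta\big)^2\le C|U|(u_1\vee u_2)^{2\beta-1}.
\]
So the second integrand in (\ref{L1}) is bounded by $C\one_{\{0<|U|<\delta\}}(u_1u_2)^{\beta-1/2}|\nabla u_1||\nabla u_2|$, and it vanishes a.e.\ where $u_1u_2=0$. By (\ref{apr}), its space-time integral is bounded and tends to zero with $\delta$.

Put
\[
A_\delta=\int_0^\zeta\!\!\int\eta_\delta''(U)|\nabla U|^2,\qquad\varepsilon_\delta=\sup_{t\le\zeta}\big\||U|\wedge\delta\big\|_1\le2m_0 .
\]
Then $\int\eta_\delta''(U)U^2\le2\varepsilon_\delta$, and $\varepsilon_\delta\to0$ a.s.\ by Dini's theorem. The third term in (\ref{L1}) is at most $\frac12\int\eta_\delta''(U)|\nabla U|^2+C\varepsilon_\delta$. Taking expectations, we get $\E A_\delta\le C$ uniformly in $\delta$. By (\ref{mink}), $\la M^\delta\ra_\zeta\le C\varepsilon_\delta A_\delta$, which tends to zero in probability. We let $\delta\to0$ in (\ref{L1}) and use (\ref{apr}) and (\ref{B}):
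\begin{equation}\label{L1b}
\|U(t)\|_1^2\le\Big(\int_0^t\|\nabla\cdot(\theta(u_2)B)\|_1\,dt'\Big)^2\le C\int_0^t\|u_2\|_{H^1}^2\,dt'\int_0^t\|B\|_{H^1}^2\,dt'\le C\int_0^t\|U\|_2^2\,dt' .
\end{equation}

\emph{Step 2: an $H^{-1}$ estimate.} The drift of $\|U\|_{H^{-1}}^2$ is
\[
-2\la\Phi(u_1)-\Phi(u_2),U-GU\ra+\cQ_G(S,S)+2\la\theta(u_1)b_1-\theta(u_2)b_2,\nabla GU\ra .
\]
The Cauchy--Schwarz inequality gives $(\Phi(u_1)-\Phi(u_2))U\ge U^2+\nu S^2$. Split $\cK$ into a bounded part and a part of small $L^1$ norm. Since $|S|\le C|U|$, Lemma \ref{Q} yields
\[
\cQ_G(S,S)\le2\nu\|S\|_2^2+\tfrac12\|U\|_2^2+C\|U\|_1^2 .
\]
The drift is thus at most $-\frac32\|U\|_2^2+C\|U\|_1^2+C(\|U\|_2+\|B\|_2)\|U\|_{H^{-1}}$. By (\ref{B}), (\ref{L1b}) and Young's inequality, the function
\[
y(t)=\E\|U(t\wedge\zeta)\|_{H^{-1}}^2+\E\int_0^{t\wedge\zeta}\|U\|_2^2\,dt'
\]
satisfies $y(t)\le C\int_0^ty$. Hence $y=0$.
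\end{proof}

\subsection{The Maximal Solution}

Weak existence and pathwise uniqueness imply strong existence, by the Yamada--Watanabe theorem \cite{Ku}. So (\ref{cut}) has a unique solution $u_N$ for all $t\ge0$ on the given stochastic basis. Because (\ref{ent1}) contains no noise, the Moser--Alikakos iteration \cite{A} applies path by path. Put
\[
\Lambda(t_0,t_1)=\int_{t_0}^{t_1}(1+\|b\|_\infty)^{d+2}\,dt .
\]

\begin{lem}\label{moser}
There is $C=C(d)$ such that, almost surely, for all $T,t_0\ge0$,
\begin{align}
\sup_{t\le T}\|u_N\|_\infty&\le C(m_0+\|u_0\|_\infty)\big(1+\Lambda(0,T)\big),\label{mo1}\\
\sup_{t_0+1\le t\le t_0+2}\|u_N\|_\infty&\le Cm_0\,\Lambda(t_0,t_0+2).\label{mo2}
\end{align}
\end{lem}

\begin{proof}
Let $y_p=\|u_N\|_p^p$, $f=u_N^{p/2}$ and $a=1+d/2$. For $p\ge2$, (\ref{ent1}) and $0\le\theta(z)\le z$ give
\[
y_p'\le-\|\nabla f\|_2^2+p^2\|b\|_\infty^2y_p .
\]
Nash's inequality gives $A\|f\|_2^2\le\|\nabla f\|_2^2+CA^a\|f\|_1^2$ for $A\ge1$. With $A=p^2(1+\|b\|_\infty^2+h)$ and any $h\ge0$, we obtain
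\[
y_p'+p^2hy_p\le Cp^{d+2}(1+\|b\|_\infty^2+h)^ay_{p/2}^2 .
\]
First take $h=0$. The numbers $k_j=\max\{m_0+\|u_0\|_\infty,\ \sup_{t\le T}\|u_N\|_{2^j}\}$ satisfy
\[
k_j\le\big(C2^{j(d+2)}(1+\Lambda(0,T))\big)^{2^{-j}}k_{j-1},\qquad j\ge1 .
\]
Iterating gives (\ref{mo1}). Next take $h=a/(t-t_0)$ and put $Y_p=(t-t_0)^{a(p-1)}y_p$. On $(t_0,t_0+2]$,
\[
Y_p'\le Cp^{d+2}(1+\|b\|_\infty)^{d+2}Y_{p/2}^2 .
\]
Since $Y_1=m_0$ and $Y_p(t_0)=0$ for $p\ge2$, the same iteration gives (\ref{mo2}).
\end{proof}

Define
\[
\tau_N=\inf\{t\ge0:\|u_N(t)\|_\infty>N\}.
\]
This is the entrance time of an open subset of $L^2$, hence a stopping time, and $u_N\le N$ on $[0,\tau_N]$. By Proposition \ref{unique}, $u_{N+1}=u_N$ on $[0,\tau_N]$, and so $\tau_N\le\tau_{N+1}$. We set $\tau=\lim_N\tau_N$ and $u=u_N$ on $[0,\tau_N]$. Letting $T\downarrow\tau_N$ in (\ref{mo1}) gives
\begin{equation}\label{exit}
N\le C(m_0+\|u_0\|_\infty)\big(1+\Lambda(0,\tau_N)\big)\qquad\text{on }\{\tau_N<\infty\}.
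\end{equation}

\begin{thm}\label{local}
Under {\bf (H-1)} and {\bf (H-2)}, $(u,v,\tau)$ is the unique maximal local solution of (\ref{main}). It conserves mass, and $\tau>0$ a.s.
\end{thm}

\begin{proof}
It is a local solution by construction, and it conserves mass by Lemma \ref{basic}. By (\ref{exit}), $\tau>0$, and $\Lambda(0,\tau)=\infty$ on $\{\tau<\infty\}$. In view of (\ref{v3}), the solution is maximal. Any other local solution solves (\ref{cut}) until its supremum exceeds $N$, and so agrees with $u_N$ up to that time. It is therefore a restriction of $(u,v,\tau)$, and it has the same lifetime if it is maximal.
\end{proof}

\section{Global Existence}

Let $(u,v,\tau)$ be the maximal solution. For $t\le\tau_N$ the cut-offs are inactive, and the last term of $\cD_\eta(\varphi)$ equals
\begin{equation}\label{transport}
-\la\eta'(u)\nabla\cdot(ub),\varphi\ra=\la\eta(u)b,\nabla\varphi\ra-\big\la(u\eta'(u)-\eta(u))\nabla\cdot b,\varphi\big\ra .
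\end{equation}
We first derive the It\^o formula for the interaction of two entropies.

\begin{prop}\label{two}
Assume {\bf (H-1)} and {\bf (H-2)}. Let $\eta_1,\eta_2\in C^2([0,\infty))$ vanish at $0$, and let $J=G$ or $J=P_\lambda$ with $\lambda>0$. Write $\eta_i$ and $q_i$ for $\eta_i(u)$ and $q_{\eta_i}(u)$. Then for $t\le\tau_N$,
\begin{align*}
d\la\eta_1,J\eta_2\ra={}&\big[\cD_{\eta_1}(J\eta_2)+\cD_{\eta_2}(J\eta_1)+\cQ_J(q_1,q_2)\big]dt\\
&+\sum_k\big[\la q_1,e_k\cdot\nabla J\eta_2\ra+\la q_2,e_k\cdot\nabla J\eta_1\ra\big]dW^k .
\end{align*}
The stochastic integral stopped at $\tau_N$ is a martingale.
\end{prop}

\begin{proof}
By (\ref{ent}) and (\ref{apr}), $d\eta_i=f_i\,dt-\sum_k\nabla\cdot(q_ie_k)\,dW^k$ in the sense of distributions, with $f_i\in L^1(0,T\wedge\tau_N;H^{-2}+L^1)$. The operator $P_\varepsilon$ maps $H^{-2}+L^1$ into $L^2$. Hence $P_\varepsilon\eta_i$ is an $L^2$-valued It\^o process. The product rule for $\la P_\varepsilon\eta_1,JP_\varepsilon\eta_2\ra$ gives the formula with $JP_{2\varepsilon}$ in place of $J$.

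The functions $\eta_i$ and $q_i$ are bounded in $L^1\cap L^\infty$ by a deterministic constant. So $JP_{2\varepsilon}\eta_i\to J\eta_i$ in $H^2\cap W^{1,\infty}$ and $\cQ_{JP_{2\varepsilon}}(q_1,q_2)\to\cQ_J(q_1,q_2)$, with uniform bounds. Dominated convergence gives the formula. The stochastic integrand is bounded by (\ref{mink}).
\end{proof}

The next lemma is the main estimate of the paper.

\begin{lem}\label{key}
Under the assumptions of Theorem \ref{thm1}, for all sufficiently large $\rho$,
\[
\E\int_0^{T\wedge\tau_N}e^{\omega t}\|b\|_\infty^\rho\,dt\le C_0+Ce^{\omega T}.
\]
The constants are independent of $N$ and $T$, and $C$ depends on the data only through $m_0$.
\end{lem}

\begin{proof}
Since $\gamma>\gamma_c$, we can fix a finite $\ell>d$ such that
\[
\vartheta:=2\gamma-3+\frac2\ell>0 .
\]
Let $p\ge\ell$ be arbitrary, and put
\[
s=p+2\gamma-1>p+1,\qquad\rho=\frac{(s-1)\ell}{\ell-1}.
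\]
For $a\ge1$ let $w_a=u(1+u)^{a-1}$. Define $X=1+\|w_s\|_1$ and $Z=X^{1/(s-1)}$. H\"older's inequality for the measure $u\,dx$, whose mass is $m_0$, gives
\begin{equation}\label{interp}
\|u\|_a^a\le\|w_a\|_1\le CZ^{a-1},\qquad1\le a\le s .
\end{equation}
In particular, by (\ref{green}),
\begin{equation}\label{Gu}
\|Gu\|_\infty\le CZ^{1-2/\ell},\qquad\big\||\nabla G|*u\big\|_\infty\le CZ^{1-1/\ell},\qquad\|u\|_\ell^\rho+\|u\|_s^s\le CX .
\end{equation}

Apply Proposition \ref{two} to $\mathcal E=\la u^p,Gu\ra$. Write $\Phi_p$ and $q_p$ for $\Phi_\eta$ and $q_\eta$ with $\eta(z)=z^p$. By (\ref{transport}) and $\Delta G=G-I$, the drift of $\mathcal E$ is $I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=-\int_\cO\big[u\Phi_p(u)+u^p\Phi(u)-2\nu q_p(u)\sigma(u)\big]dx,\\
I_2&=\la\Phi_p(u),Gu\ra+\la\Phi(u),G(u^p)\ra+\cQ_G(q_p(u),\sigma(u))-2\nu\la q_p(u),\sigma(u)\ra,\\
I_3&=\la u^pb,\nabla Gu\ra+\la ub,\nabla G(u^p)\ra-(p-1)\la u^p\nabla\cdot b,Gu\ra,\\
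I_4&=-p(p-1)\la u^{p-2}|\nabla u|^2,Gu\ra .
\end{align*}
Since $Gu\ge0$, we have $I_4\le0$.

To estimate $I_1$, expand the square to see that
\[
z\Phi_p(z)+z^p\Phi(z)-2\nu q_p(z)\sigma(z)=2z^{p+1}+\nu\int_0^z\!\!\int_0^zp\,\xi^{p-1}\big(\sigma'(\xi)-\sigma'(\xi')\big)^2d\xi\,d\xi' .
\]
For $z\ge1$, the strip $\{\xi\le\delta z\}$ contributes at most $C\delta z^{2\gamma}$ to the double integral in (H-3). For a small fixed $\delta$ and all large $z$, the region $\{\xi>\delta z\}$ therefore contributes at least $cz^{2\gamma}$. So the expression above is nonnegative, and it is at least $cz^s$ for large $z$. It is thus bounded below by $c_1z(1+z)^{s-1}-Cz$ for some $c_1>0$, and
\begin{equation}\label{I1}
I_1\le-c_1X+C .
\end{equation}

For $I_2$, (H-3) gives
\[
\Phi_p(u)\le Cw_{s-1},\qquad\Phi(u)\le Cw_{s-p},\qquad|q_p(u)|\le Cw_{s-\gamma},\qquad|\sigma(u)|\le Cw_\gamma .
\]
By Lemmas \ref{lin} and \ref{Q}, $I_2\le C\sum_{a\in\{1,p,\gamma\}}\la w_a,\cK*w_{s-a}\ra$. Where $|x-y|\le\delta$ we use $w_a(x)w_{s-a}(y)\le w_s(x)+w_s(y)$. Where $|x-y|>\delta$ the kernel is bounded and we use (\ref{interp}). This gives $I_2\le C\delta^\alpha X+C_\delta Z^{s-2}$. Also $\mathcal E\le CZ^{p-2/\ell}$ by (\ref{interp}) and (\ref{Gu}). Since $X=Z^{s-1}$, for every $\varepsilon>0$ we have
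\begin{equation}\label{I2}
I_2+\omega\mathcal E\le\varepsilon X+C_\varepsilon .
\end{equation}

Each of the first two terms of $I_3$ is at most $\|b\|_\infty\|u\|_p^p\,\||\nabla G|*u\|_\infty$. Since $ps/(s-1)\le s$, (\ref{interp}) gives $\|u^p\|_{s/(s-1)}\le CZ^{p-1+1/s}$. Hence
\begin{align}
I_3&\le C\|b\|_\infty Z^{p-1/\ell}+C\|\nabla\cdot b\|_sZ^{p+1/s-2/\ell}\nonumber\\
&=CZ^{-\vartheta}\big(\|b\|_\infty X^{1-1/\rho}+\|\nabla\cdot b\|_sX^{1-1/s}\big)\nonumber\\
&\le\varepsilon\big(\|b\|_\infty^\rho+\|\nabla\cdot b\|_s^s+X\big)+C_\varepsilon .\label{I3}
\end{align}
The equality uses $p-2/\ell=s-2-\vartheta$ and $(s-1)/\rho=1-1/\ell$. The last step uses Young's inequality and $\vartheta>0$.

Now integrate $d(e^{\omega t}\mathcal E)$ up to $T\wedge\tau_N$ and take expectations. As $\mathcal E\ge0$, (\ref{I1})--(\ref{I3}) give
\[
(c_1-2\varepsilon)\,\E\int_0^{T\wedge\tau_N}e^{\omega t}X\,dt\le\mathcal E(0)+C_\varepsilon e^{\omega T}+\varepsilon\,\E\int_0^{T\wedge\tau_N}e^{\omega t}\big(\|b\|_\infty^\rho+\|\nabla\cdot b\|_s^s\big)dt .
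\]
By (\ref{v1}), (\ref{v2}) and (\ref{Gu}),
\begin{equation}\label{bX}
\int_0^{T\wedge\tau_N}e^{\omega t}\big(\|b\|_\infty^\rho+\|\nabla\cdot b\|_s^s\big)dt\le C_0+C\int_0^{T\wedge\tau_N}e^{\omega t}X\,dt .
\end{equation}
The process $X$ is bounded before $\tau_N$, so for small $\varepsilon$ we can absorb the last term. We obtain $\E\int_0^{T\wedge\tau_N}e^{\omega t}X\,dt\le C_0+Ce^{\omega T}$. A second use of (\ref{bX}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $n\ge1$ and apply Lemma \ref{key} with $\rho\ge n(d+2)$. By (\ref{exit}) and Markov's inequality,
\[
\Pb(\tau\le T)\le\Pb(\tau_N\le T)\le\frac{C(m_0+\|u_0\|_\infty)}N\,\E\big[1+\Lambda(0,T\wedge\tau_N)\big].
\]
The expectation is bounded uniformly in $N$, so $\tau=\infty$ almost surely. Uniqueness and conservation of mass are contained in Theorem \ref{local}.

Letting $N\to\infty$, we see that Lemma \ref{moser} holds for $u$ and that Lemma \ref{key} holds without stopping. By Jensen's inequality,
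\[
\E\,\Lambda(t_0,t_0+2)^n\le C+Ce^{-\omega t_0}\,\E\int_0^{t_0+2}e^{\omega t}\|b\|_\infty^\rho\,dt\le C+C_0e^{-\omega t_0}.
\]
Thus (\ref{moments}) follows from (\ref{mo2}) when $t\ge1$, and from (\ref{mo1}) when $t<1$.
\end{proof}

\section{The Case of Slowly Growing Noise}

In this section we prove Theorem \ref{thm2}. Thus $\cO=\R^d$ and $v=Gu$. We start with the second moment $V(t)=\int|x|^2u(t)\,dx$.

\begin{lem}\label{virial}
For $t\le\tau_N$,
\[
dV=\Big[2d\int\Phi(u)\,dx-\chi\la u,\Gamma*u\ra\Big]dt+dM^V,\qquad\Gamma=(d-2)G+2\,G*G,
\]
where $M^V$ is a martingale with $d\la M^V\ra\le8\nu\big(\int|x||\sigma(u)|\,dx\big)^2dt$.
\end{lem}

\begin{proof}
Test the equation with $|x|^2$, as Lemma \ref{basic} allows, and use (\ref{mink}). By symmetry,
\[
2\int u\,x\cdot b\,dx=\chi\iint(x-y)\cdot\nabla G(x-y)\,u(x)u(y)\,dx\,dy .
\]
The Fourier transform shows that $x\cdot\nabla G=-\Gamma$.
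\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
The kernel $\Gamma$ is positive and radially decreasing. Its limit at the origin is $1/(2\pi)$ if $d=2$ and $+\infty$ if $d\ge3$. When $V\le\delta^3$, the ball of radius $\delta$ about the origin carries mass at least $m_0-\delta$. The drift of $V$ is then at most
\[
2d(1+\nu\|\sigma'\|_\infty^2)m_0-\chi(m_0-\delta)^2\inf_{|x|\le2\delta}\Gamma(x).
\]
By our assumptions, this equals some $-c<0$ for a small fixed $\delta$. Let $\zeta=T\wedge\tau_N\wedge\inf\{t:V\ge\delta^3\}$. Then $\E V(\zeta)+c\,\E\zeta\le V(0)$, and hence
\[
\Pb(\tau_N>T)\le V(0)\big(\delta^{-3}+(cT)^{-1}\big).
\]
Let $N\to\infty$ and note that $V(0)=O(r^2)$.
\end{proof}

From now on $d\ge3$ and $1<\gamma\le\gamma_c$. We shall choose $\sigma$ small and rapidly oscillating, so that (\ref{itoform}) behaves like a porous medium equation after smoothing in space. Put $m=2\gamma-1$ and $\gamma'=\gamma/(\gamma-1)$. Then $1<\gamma<m\le2-\frac2d$ and $\gamma'>2$. For integers $n\ge1$ let
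\[
D_n=mn^{m-1}+\gamma n^{\gamma-1},\qquad R_n=2^{n\gamma'},\qquad\lambda_n=(2^{-n}R_n^{-4})^{\gamma'},\qquad\delta_n=2^{-n}\lambda_n ,
\]
and
\[
\psi_n(z)=(z-n)_+-(z-n-1)_+,\qquad h_n(z)=\tfrac12\psi_n(z)^2+(z-n-1)_+,\qquad H=\sum_{n\ge1}\frac{D_n}nh_n .
\]
Note that $h_n''=\one_{(n,n+1)}$.

\begin{lem}\label{sigma}
There is $\sigma\in C^\infty([0,\infty))$ of order $\gamma$, vanishing on $[0,1]$ and at the integers, such that
\begin{equation}\label{osc}
|\sigma(z)|\le\delta_n,\qquad|\Phi(z)-\Phi(n)-D_n(z-n)|\le\delta_n\qquad\text{for }z\in[n,n+1],\ n\ge1 .
\end{equation}
Moreover, for all $z\ge0$,
\begin{equation}\label{PhiH}
2d\,\Phi(z)-2(d-2)H(z)\le-cz^\gamma+Cz,\qquad H(z)\le\frac{z^m}{m-1}+C(z^\gamma+z).
\end{equation}
\end{lem}

\begin{proof}
On $[n,n+1]$ take
\[
\sigma(z)=\sqrt{2(D_n-1)/\nu}\ \varrho_n(z)\,\frac{\sin(j_nz)}{j_n},\qquad\varrho_n\in C_c^\infty((n,n+1)),\quad0\le\varrho_n\le1 .
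\]
As $j_n\to\infty$, uniformly on this interval, $\sigma\to0$ and $\nu\int_n^z\sigma'^2\to(D_n-1)\int_n^z\varrho_n^2$. First choose $\varrho_n$ close to $1$ in $L^2(n,n+1)$, and then choose $j_n\ge\|\varrho_n'\|_\infty$ large. This gives (\ref{osc}) and $|\sigma'|\le C\sqrt{D_n}\le Cn^{\gamma-1}$.

For $z\ge1$ it follows that $\Phi(z)=z^m+z^\gamma+O(z)$. The double integral in (H-3) equals $\frac2\nu z(\Phi(z)-z)-2\sigma(z)^2$, which is asymptotic to $\frac2\nu z^{2\gamma}$. So $\sigma$ is of order $\gamma$.

For $z\ge1$ we also have $H''(z)=mz^{m-2}+\gamma z^{\gamma-2}+O(z^{m-3})$. The error is integrable because $m<2$, so $H(z)=\frac{z^m}{m-1}+\frac{z^\gamma}{\gamma-1}+O(z)$. On $[0,1]$ we have $\Phi(z)=z$ and $H=0$. Now (\ref{PhiH}) follows from $d\le\frac{d-2}{m-1}<\frac{d-2}{\gamma-1}$.
\end{proof}

Fix this $\sigma$. In what follows, constants depend only on $d,\gamma,\nu,\chi$ and $m_0$. Put $Y=\|u\|_\gamma^\gamma$. By Lemma \ref{lin} and $\nabla\cdot b=\chi(v-u)$,
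\begin{equation}\label{bb}
\|b\|_1+\|\nabla\cdot b\|_1\le C,\qquad\|\nabla b\|_\gamma\le CY^{1/\gamma}.
\end{equation}
We use the free energy
\[
F(u)=\int H(u)\,dx-\frac\chi2\la u,Gu\ra .
\]
By (\ref{ent1}), only the Laplacian appears in the balance of $\int H(u)$. To recover the larger diffusivity $D_n$, we smooth each layer $w_n=\psi_n(u)$ at its own scale. (This $w_n$ is unrelated to $w_a$ in Section 4.) Define
\[
\widetilde h_n=\frac12\|P_{\lambda_n}w_n\|_2^2+\int(u-n-1)_+\,dx,\qquad\widetilde F=\sum_{n\ge1}\frac{D_n}n\widetilde h_n-\frac\chi2\la u,Gu\ra .
\]
Before $\tau_N$, only the terms with $n<N$ are nonzero.

Take $\eta$ in (\ref{ent1}) with $\one_{[n,n+1]}\le\eta''\le\one_{[n-1,n+2]}$. Then $\int\eta(u_0)\le3m_0$. The right side of (\ref{ent1}) equals $-\la\int_0^u\xi\eta''(\xi)d\xi,\nabla\cdot b\ra$, which is at most $Cn$. This and Plancherel's theorem give
\begin{equation}\label{layer}
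\int_0^{1\wedge\tau_N}\|\nabla w_n\|_2^2\,dt\le Cn,\qquad0\le\int h_n(u)\,dx-\widetilde h_n\le\lambda_n\|\nabla w_n\|_2^2 .
\end{equation}

\begin{lem}\label{band}
Let $E_n=\{n<u\le n+1\}$ and $\Theta_n=1+Y+\|\nabla w_n\|_2^2$. For $t\le\tau_N$,
\[
\frac{D_n}n\,d\widetilde h_n\le\Big[D_n\la w_n,\nabla\cdot b\ra+\int_{E_n}u|b|^2\,dx+Cn^{m-3}+Cn^22^{-n}\Theta_n\Big]dt+dM^n,
\]
where $M^n$ is a martingale with $d\la M^n\ra\le C4^{-n}dt$.
\end{lem}

\begin{proof}
We omit the index $n$ from $w,\widetilde h,D,R,\lambda,\delta,E,\Theta$. Put $y=P_\lambda w$ and $\bar y=P_{2\lambda}w$. The functions $w,y,\bar y$ take values in $[0,1]$ and have integral at most $m_0$. We have
\begin{equation}\label{wy}
\|w-y\|_2+\|w-\bar y\|_2\le C\sqrt\lambda\,\|\nabla w\|_2,\qquad\sqrt\lambda\le\lambda^{1/\gamma'}=2^{-n}R^{-4}.
\end{equation}
Since $\gamma'>2$, H\"older's inequality and (\ref{bb}) give
\begin{equation}\label{wy2}
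\int\big(|w-y|+|w-\bar y|\big)|\nabla\cdot b|\,dx\le C\big(\lambda\|\nabla w\|_2^2\big)^{1/\gamma'}Y^{1/\gamma}\le C2^{-n}\Theta .
\end{equation}
Split $b=b'+b''$, where $b'=b\min\{1,R/|b|\}$. By (\ref{bb}), the set $\{|b|>R\}$ has measure at most $C/R$. Therefore
\begin{equation}\label{tail}
\|\nabla b''\|_1\le C\int_{\{|b|>R\}}|\nabla b|\,dx\le CR^{-1/\gamma'}Y^{1/\gamma}\le C2^{-n}\Theta .
\end{equation}

\emph{Step 1: the It\^o formula.} In the definition of $\widetilde h$, including that of $\psi_n$, replace $(\cdot)_+$ by a smooth convex function $\jmath$ that vanishes on $(-\infty,0]$ and has $0\le\jmath'\le1$. Apply Proposition \ref{two} with $J=P_{2\lambda}$ to the first term, and (\ref{ent1}) to the second. The terms containing $|\nabla u|^2$ add up to
\[
-\int\big[\jmath''(u-n)\,\bar y_\jmath+\jmath''(u-n-1)(1-\bar y_\jmath)\big]|\nabla u|^2\,dx\le0,
\]
where $\bar y_\jmath\in[0,1]$ is the corresponding version of $\bar y$. Discard them and let $\jmath'\uparrow\one_{(0,\infty)}$. With $q=\sigma(n+w)$, dominated convergence gives
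\begin{align*}
d\widetilde h\le{}&\Big[\la\Phi(n+w)-\Phi(n),\Delta\bar y\ra+\tfrac12\cQ_{P_{2\lambda}}(q,q)-\la\nabla\cdot(ub),\one_E\bar y+\one_{\{u>n+1\}}\ra\Big]dt\\
&+\sum_k\la q,e_k\cdot\nabla\bar y\ra\,dW^k .
\end{align*}
By (\ref{osc}), $|q|\le\delta\one_{\{u>n\}}$. Hence $\cQ_{P_{2\lambda}}(q,q)\le C\delta^2/\lambda$, and the stochastic integrand has $\ell^2$ norm at most $C\delta/\sqrt\lambda\le C2^{-n}$. By (\ref{osc}) and $\|\Delta\bar y\|_1\le C/\lambda$, the first term is at most $-D\|\nabla y\|_2^2+C\delta/\lambda$.

For the third term, write $\one_E\bar y+\one_{\{u>n+1\}}=w-\one_E(w-\bar y)$. Note that $u=n+w$ on $E$ and $\nabla w=\one_E\nabla u$. Integrating by parts, we find that the bracket is at most
\begin{equation}\label{drift}
-D\|\nabla y\|_2^2-\la nw+\tfrac12w^2,\nabla\cdot b\ra+\la b\cdot\nabla w+\one_Eu\,\nabla\cdot b,\ w-\bar y\ra+C2^{-n}.
\end{equation}

\emph{Step 2: the third term of (\ref{drift}) is at most $Cn2^{-n}\Theta$.} For the part containing $\one_Eu\nabla\cdot b$, this follows from (\ref{wy2}). By (\ref{wy}),
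\[
|\la b'\cdot\nabla w,w-\bar y\ra|\le CR\sqrt\lambda\,\|\nabla w\|_2^2\le C2^{-n}\Theta .
\]
For $b''$ we argue as in the commutator lemma of DiPerna and Lions \cite{DL}. Integration by parts and symmetrization give
\begin{align*}
\la b''\cdot\nabla w,w-\bar y\ra={}&\la\nabla\cdot b'',w\bar y-\tfrac12w^2\ra\\
&+\frac12\iint w(x)w(x')\big(b''(x)-b''(x')\big)\cdot\nabla P_{2\lambda}(x-x')\,dx\,dx' .
\end{align*}
Since $0\le w\le1$ and $\int|x||\nabla P_{2\lambda}(x)|\,dx\le C$, this is at most $C\|\nabla b''\|_1$. Now apply (\ref{tail}).

\emph{Step 3: use of the dissipation.} For $\xi\in[0,1]$ define
\[
a(\xi)=\sqrt{n(n+\xi)},\qquad a_R(\xi)=a(\xi)\min\{1,R\xi,R(1-\xi)\}.
\]
Let $A$ and $A_R$ be their primitives vanishing at $0$. Then $|A-A_R|\le Cn/R$. The function $a_R$ has Lipschitz constant at most $CnR$ and vanishes at $0$ and $1$. By Young's inequality and integration by parts,
\[
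-D\|\nabla y\|_2^2\le-2\la\nabla y,a_R(y)b'\ra+\frac1D\|a_R(y)b'\|_2^2=2\la A_R(y),\nabla\cdot b'\ra+\frac1D\|a_R(y)b'\|_2^2 .
\]
In the first term, replace in turn $b'$ by $b$, $A_R$ by $A$, and $y$ by $w$. By (\ref{tail}), (\ref{bb}) and (\ref{wy2}) respectively, each replacement costs at most $Cn2^{-n}\Theta$. For the second term, $a_R(w)^2\le nu\one_E$ and (\ref{wy}) give
\[
\|a_R(y)b'\|_2^2\le\|a_R(w)b'\|_2^2+Cn^2R^4\|y-w\|_2\|y+w\|_2\le n\int_Eu|b|^2\,dx+Cn^22^{-n}\Theta .
\]
Thus (\ref{drift}) is at most
\[
\la2A(w)-nw-\tfrac12w^2,\nabla\cdot b\ra+\frac nD\int_Eu|b|^2\,dx+Cn^22^{-n}\Theta .
\]
The derivative of $2A(\xi)-n\xi-\frac12\xi^2$ is $n-(\sqrt{n+\xi}-\sqrt n)^2=n+O(1/n)$. By (\ref{bb}), the first term is therefore at most $n\la w,\nabla\cdot b\ra+C/n$. Multiplying by $D/n\le Cn^{m-2}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
We may assume that $T\le1$ and $V(0)\le1$. Apply Proposition \ref{two} with $J=G$ and $\eta_1(z)=\eta_2(z)=z$. Since $\cQ_G(\sigma(u),\sigma(u))\ge0$,
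\[
\frac\chi2\,d\la u,Gu\ra\ge\Big[\la\Phi(u),\nabla\cdot b\ra+\int u|b|^2\,dx\Big]dt+\sum_k\la\sigma(u),e_k\cdot b\ra\,dW^k .
\]
The stochastic integrand is bounded by $C$, because $|\sigma|\le1$ and $\|b\|_1\le C$. By (\ref{osc}), $|\Phi(u)-\sum_nD_nw_n|\le2$. Sum the inequalities of Lemma \ref{band} over $n<N$ and subtract the one above. Using (\ref{bb}), (\ref{layer}) and $\sum_nn^{m-3}<\infty$, we obtain for $t\le T\wedge\tau_N$
\begin{equation}\label{F}
\widetilde F(t)\le F(u_0)+C+C\int_0^tY\,dt'+M^F_t,\qquad\la M^F\ra_t\le C .
\end{equation}

Put $S(t)=\int_0^t\widetilde F\,dt'$. By (\ref{layer}), $\int_0^tF(u)\,dt'\le S(t)+C$. By Lemma \ref{virial} and (\ref{PhiH}), the drift of $V$ is at most $2(d-2)F(u)-cY+C$. Since $|\sigma(z)|\le z$, it follows that
\begin{equation}\label{V}
V(t)+c\int_0^tY\,dt'\le C+2(d-2)S(t)+M^V_t,\qquad d\la M^V\ra\le CV\,dt .
\end{equation}

Let $L\ge1$ be large and put $\zeta=T\wedge\tau_N\wedge\inf\{t:V\ge L^{3/2}\}$. By Doob's inequality, the event
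\[
\Omega_L=\Big\{\sup_{t\le\zeta}\big(|M^F_t|+|M^V_t|\big)\le L\Big\}
\]
has probability at least $1-CL^{-1/2}$. On $\Omega_L$, use (\ref{V}) to bound $\int_0^tY$ in (\ref{F}). For $t\le\zeta$ and fixed constants $C_1,C_2,C_3>0$, we get
\[
0\le V(t)\le C_1L+2(d-2)S(t),\qquad S'(t)\le F(u_0)+C_2L+C_3S(t).
\]
Suppose that
\begin{equation}\label{neg}
F(u_0)\le-C_2L-C_1L/T .
\end{equation}
Since $S(0)=0$, the differential inequality gives $S(t)\le-C_1Lt/T$. Hence $0\le V(t)\le C_1L(1-2t/T)$ for $t\le\zeta$. If $L>C_1^2$, it follows that $\zeta\le T/2$ and $V(\zeta)<L^{3/2}$, so that $\tau_N=\zeta\le T$ on $\Omega_L$. Letting $N\to\infty$, we conclude that (\ref{neg}) implies
\[
\Pb(\tau\le T)\ge1-CL^{-1/2}.
\]

It remains to show that $F(u_0)\to-\infty$ as $r\to0$, where $u_0=r^{-d}\phi(\cdot/r)$. These data all have the same mass. We have $\|u_0\|_a^a=r^{-d(a-1)}\|\phi\|_a^a$ for $a\ge1$, and
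\[
r^{d-2}\la u_0,Gu_0\ra=\la\phi,(r^2-\Delta)^{-1}\phi\ra\longrightarrow\la\phi,(-\Delta)^{-1}\phi\ra>0 .
\]
Also $d(\gamma-1)<d(m-1)\le d-2$, with equality only for $\gamma=\gamma_c$. By (\ref{PhiH}),
\[
\limsup_{r\to0}r^{d-2}F(u_0)\le\one_{\{\gamma=\gamma_c\}}\frac{\|\phi\|_m^m}{m-1}-\frac\chi2\la\phi,(-\Delta)^{-1}\phi\ra .
\]
The right side is negative if $\gamma<\gamma_c$. If $\gamma=\gamma_c$, it is negative for all large multiples of a fixed profile, because $m<2$. So for each $L$, (\ref{neg}) holds for all small $r$. Since $L$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
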